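\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title[Finite energy foliations without genericity]{Finite energy foliations without genericity and the restricted three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,\xi)$ be a separating contact-type hypersurface in a blow-up of a ruled symplectic four-manifold. We prove that every contact form for $\xi$, with every adapted almost complex structure, admits a finite energy foliation by punctured spheres. No nondegeneracy, convexity or linking condition is imposed. The binding is a compact set of periodic orbits of bounded action, and it is finite if the form is nondegenerate. Its complement carries a continuous foliation with smooth leaves transverse to the flow. The theorem covers all strongly fillable planar contact manifolds and all compact contact-type hypersurfaces in $\R^4$. Invariance under translations is obtained by a recurrence argument in place of Fredholm theory.

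As an application, the compact regularized energy surfaces of the circular planar restricted three-body problem carry such foliations for every mass ratio and every regular energy below the second Lagrange value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite energy foliation fills a contact three-manifold, away from some periodic orbits, with surfaces transverse to the Reeb flow. Hofer, Wysocki and Zehnder \cite{HWZ03} proved that one exists for every nondegenerate contact form on the tight three-sphere and a generic almost complex structure. Two restrictions keep this theorem from applying to a given Hamiltonian system. Nondegeneracy can hardly ever be checked, and the energy surface is often not a sphere. In the restricted three-body problem it is $\R P^3$ or $\R P^3\#\R P^3$.

Liu and Salom\~ao \cite{LS1} deal with both restrictions by prescribing the binding and assuming that certain other periodic orbits do not exist. This assumption has to be verified for each system, and their verifications \cite{LS1,LS2,LS3} cover special ranges of the parameters. The purpose of this paper is to show that if the binding is not prescribed, then a foliation always exists, under a hypothesis on the contact structure alone.

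\subsection{The setting}

Let $(M,\xi)$ be a closed connected co-oriented contact three-manifold. Let $\alpha$ be a contact form for $\xi$, with Reeb vector field $R$ and Reeb flow $\varphi_t$. Write $a$ for the first coordinate on $\R\times M$, and $\tau_c$ for the translation $a\mapsto a+c$. Let $\J(\alpha)$ be the set of translation invariant almost complex structures $J$ with $J\partial_a=R$ and $J\xi=\xi$ that are compatible with $d\alpha$ on $\xi$. A \emph{trivial cylinder} is a set $\R\times P$, where $P$ is a simple periodic orbit.

\begin{defi}\label{def:fef}
A finite energy foliation adapted to $\alpha$ and $J$, with energy bound $A$, is a translation invariant partition of $\R\times M$ into embedded $J$-holomorphic punctured spheres of Hofer energy at most $A$, with the following properties.
\begin{itemize}
\item[(i)] The trivial cylinders of the partition fill $\R\times\B$, where $\B\subset M$ is compact and non-empty. The set $\B$ is called the binding.
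\item[(ii)] Every other member projects diffeomorphically onto a properly embedded surface in $M\setminus\B$ transverse to $R$. Its asymptotic limits cover orbits in $\B$.
\item[(iii)] These surfaces are the leaves of a foliation $\F$ of $M\setminus\B$. Locally, in a flow box, they are graphs of smooth functions that depend continuously, in the $C^\infty$-topology, on a transverse parameter.
\end{itemize}
\end{defi}

The orbits in $\B$ have action at most $A$. Hence $\B$ is a finite link whenever there are finitely many such orbits, for instance if $\alpha$ is nondegenerate.

\begin{defi}\label{def:ruled}
We say that $(M,\xi)$ is of ruled type if $M$ embeds as a separating hypersurface in a closed connected symplectic four-manifold $(X,\omega)$ such that $\omega|_M=d\alpha_0$ for a contact form $\alpha_0$ of $\xi$, and $X$ contains a symplectically embedded sphere $F$ with $F\cdot F=0$.
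\end{defi}

There are two main classes of examples.
\begin{itemize}
\item[(a)] Every strongly fillable contact manifold supported by a planar open book is of ruled type. Indeed, capping off the pages closes up any filling to a manifold $X$ as above \cite{Et}. This class contains all tight lens spaces \cite{Hon,Sch} and the tight $S^1\times S^2$, and it is closed under connected sums.
\item[(b)] Every compact connected contact-type hypersurface in $\R^4$, $T^*S^2$ or $T^*T^2$ is of ruled type. Indeed, after rescaling, a compact subset of any of these spaces embeds in $S^2\times S^2$, near a point, the antidiagonal or a product of equators.
\end{itemize}

\subsection{The main abstract result}

\begin{thm}\label{thm:main}
Let $(M,\xi)$ be of ruled type, and let $\alpha$ be any contact form for $\xi$. There exists $A>0$ such that, for every $J\in\J(\alpha)$, there is a finite energy foliation adapted to $\alpha$ and $J$ with energy bound $A$.
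\end{thm}

The proof starts from the holomorphic spheres of $X$ in the class of $F$. Stretching the neck along $M$ turns them into curves in $\R\times M$ that do not cross each other. There is no reason for this family to be invariant under translations, so its projection to $M$ need not be a foliation. In \cite{HWZ03}, invariance is deduced from index computations that use both the topology of $S^3$ and genericity.

Here we let the translations act on the compact space of all such families and pass to a minimal set. By Baire's theorem, a family in the minimal set contains curves of controlled asymptotic size at arbitrarily distant heights. Two such curves are disjoint, and their leading asymptotic terms cannot cancel. Siefring's intersection formula then shows that they stay disjoint when one of them is translated by any amount, unless they become equal. This property survives limits, which removes the nondegeneracy assumption.

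In $\R^4$ the constant $A$ and the type of the leaves can be controlled. Let $B^2(A)$ be the open disk of area $A$.

\begin{thm}\label{thm:R4}
Let $M\subset B^2(A)\times\R^2$ be a compact connected hypersurface, and suppose that a primitive of the standard symplectic form of $\R^4$ restricts to a contact form $\alpha$ on $M$. For every $J\in\J(\alpha)$ there is a finite energy foliation with energy bound $A$, all of whose members have exactly one positive puncture.
\end{thm}

\begin{cor}\label{cor:link}
In Theorem \ref{thm:main} or \ref{thm:R4}, assume that $H_1(M;\mathbb Q)=0$. Then every periodic orbit outside $\B$ has non-zero linking number with an orbit in $\B$. In particular, on any star-shaped hypersurface in $B^2(A)\times\R^2$, every simple periodic orbit of action greater than $A$ is linked with one of action at most $A$.
\end{cor}

For nondegenerate forms, the leaves fail to be global surfaces of section only in the presence of a binding orbit that behaves like the Lyapunov orbit in \cite{LS1}.

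\begin{thm}\label{thm:alt}
Let $\alpha$ be nondegenerate, and consider a finite energy foliation adapted to it. At least one of the following holds.
\begin{itemize}
\item[(i)] Every leaf of $\F$ is a genus zero global surface of section: each trajectory outside $\B$ meets it in both time directions.
\item[(ii)] The binding contains a hyperbolic orbit that is approached by leaves with the framing of its stable and unstable manifolds.
\end{itemize}
\end{thm}

\subsection{The main application}

In rotating coordinates $q,p\in\C$, the circular planar restricted three-body problem with mass ratio $0<\mu<1$ has the Hamiltonian
\[
H(p,q)=\frac12|p+iq|^2+U(q),\qquad U(q)=-\frac{\mu}{|q-1+\mu|}-\frac{1-\mu}{|q+\mu|}-\frac12|q|^2 .
\]
Let $L_1(\mu)<L_2(\mu)$ be its two lowest critical values. After regularization of collisions, $H^{-1}(E)$ has two compact components diffeomorphic to $\R P^3$ if $E<L_1(\mu)$. It has one compact component, diffeomorphic to $\R P^3\#\R P^3$, if $L_1(\mu)<E<L_2(\mu)$. Above $L_2(\mu)$ there is no compact component.

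\begin{thm}\label{thm:3bp}
Let $0<\mu<1$, and let $E<L_2(\mu)$ with $E\neq L_1(\mu)$. On each compact regularized component of $H^{-1}(E)$, the flow is a reparametrization of the Reeb flow of a contact form $\alpha$. For every $J\in\J(\alpha)$ there is a finite energy foliation adapted to $\alpha$ and $J$.
\end{thm}

Compact regular levels of mechanical Hamiltonians are of contact type, see \cite[Chapter 4]{HZ}, and so are the levels of Finsler metrics. Theorem \ref{thm:main} and the examples in (b) therefore give the following statement. It includes the double pendulum at every regular energy.

\begin{cor}
Every compact connected regular energy surface of a Hamiltonian of the form kinetic plus potential energy on $\R^2$, $S^2$ or $T^2$ carries a finite energy foliation. The same is true for every Finsler geodesic flow on $S^2$ or $T^2$.
\end{cor}

\begin{rem}
The following is not proved here. We do not identify the binding. In particular, Theorem \ref{thm:3bp} does not say that the foliation is of type $3-2-3$, and it does not settle dynamical convexity. For degenerate forms we do not show that the binding is finite, and Theorem \ref{thm:main} has no content if all orbits are periodic with action at most $A$. Finally, the foliations of \cite{HWZ03} are smooth, while Definition \ref{def:fef} only asks for transverse continuity and imposes no product structure along $\R\times\B$.
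\end{rem}

\subsection{Related works}

The closest earlier result is the following.

\begin{thm}[Hofer--Wysocki--Zehnder \cite{HWZ03}]
A nondegenerate contact form on the tight three-sphere, with a generic $J\in\J(\alpha)$, admits a finite energy foliation. Its binding is finite, and its members have genus zero and one positive puncture.
\end{thm}

The use of neck stretching is taken from that paper. On other manifolds, foliations have been constructed for specially chosen contact forms: forms adapted to planar open books \cite{Ab,We2}, certain overtwisted forms \cite{We1}, and forms obtained by connected sum \cite{FS}. For possibly degenerate forms, they have been obtained under convexity, index or linking assumptions \cite{HWZ98,dPHKS,LS1}. The approximation by nondegenerate forms goes back to \cite{HWZ98}. Colin, Dehornoy and Rechtman \cite{CDR} found broken book decompositions for all nondegenerate forms on all three-manifolds, with pages that need not be holomorphic or planar. To our knowledge, Theorem \ref{thm:main} is new in this generality even for nondegenerate forms.

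Limits of translated pieces of holomorphic curves are used to find invariant sets by Fish and Hofer \cite{FH}, and by Cristofaro-Gardiner and Prasad \cite{CGP}. The latter also work with a compact space of such limits, regarded as closed sets. Our analytic tools are the compactness theorem of Fish \cite{Fi} and the intersection theory of Siefring \cite{Si1,Si2}.

In the restricted three-body problem, the contact property up to slightly above $L_1(\mu)$ is due to Albers, Frauenfelder, van Koert and Paternain \cite{AFKP}. Liu and Salom\~ao constructed foliations with explicit binding for $\mu$ near $1/2$ up to slightly above $L_1(\mu)$ \cite{LS1}, in Hill's lunar problem \cite{LS2}, and for small $\mu$ up to slightly above $L_2(\mu)$ \cite{LS3}. In those ranges their conclusions are more precise than Theorem \ref{thm:3bp}.

\section{Preliminaries}

\subsection{Pseudo-holomorphic curves}

Let $I\subset\R$ be an open interval. Let $\tilde u=(a,u):(S,j)\to I\times M$ be a proper $J$-holomorphic map that is non-constant on every component of $S$. For a regular value $c$ of $a$, orient $a^{-1}(c)$ as the boundary of $\{a\le c\}$ and put
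\[
\A(\tilde u,c)=\int_{a^{-1}(c)}u^*\alpha .
\]
The Cauchy--Riemann equation gives $u^*\alpha=-da\circ j$ and $u^*d\alpha\ge0$. Thus each circle of $a^{-1}(c)$ contributes positively to $\A(\tilde u,c)$, and
\begin{equation}\label{eq:slices}
\int_{\{b\le a\le c\}}u^*d\alpha=\A(\tilde u,c)-\A(\tilde u,b),\qquad
\int_{\{b\le a\le c\}}da\wedge u^*\alpha=\int_b^c\A(\tilde u,s)\,ds .
\end{equation}
The second expression is also the Dirichlet energy of $a$. If $S$ is a punctured sphere and $I=\R$, the Hofer energy equals $\sup_c\A(\tilde u,c)$.

An \emph{irreducible curve} is the image of such a map from a finitely punctured sphere to $\R\times M$ that has finite energy and is injective outside a discrete set. It is either a trivial cylinder or has finite positive $d\alpha$-area. In the second case we call it \emph{nontrivial}. A nontrivial curve is different from all its translates $\tau_c$, $c\ne0$, and the projection of $du$ to $\xi$ along $R$ has isolated zeros \cite{HWZ95}. At each puncture, suitable small loops converge to a periodic orbit, called an asymptotic limit \cite{Ho}.

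A \emph{curve} is a finite, possibly empty, union of irreducible curves, called its components. Its energy is the sum of their energies. Let $\CC_A$ be the set of curves of energy at most $A$. Let $\CC^1_A\subset\CC_A$ consist of the curves all of whose components have one positive puncture.

We use positivity of intersections throughout, see \cite[Appendix E]{MS}. Two distinct local branches meet in isolated points of positive index, and the index is $1$ only if both are immersed and transverse.

\subsection{Compactness properties}

Curves are regarded as closed subsets of $\R\times M$. The set of all closed subsets is a compact metrizable space in the topology of local Hausdorff convergence.

Call a map $\tilde u$ as above \emph{rooted} if, for all regular values $b<c$, each connected component of $\{b\le a\le c\}$ has at most one boundary circle at level $c$. An irreducible curve is rooted if and only if it has one positive puncture. Indeed, two positive punctures give two such circles for $b\ll0\ll c$. Conversely, two such circles cut off disjoint punctured disks, and by Stokes' theorem each of them contains a positive puncture.

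\begin{lem}\label{lem:compact}
Let $\alpha_l\to\alpha$ and $J_l\to J$ in $C^\infty$, with $J_l\in\J(\alpha_l)$. Let $n_l\to\infty$, where $n_l=\infty$ is allowed. Let $\tilde u_l:S_l\to(-n_l,n_l)\times M$ be $J_l$-holomorphic maps as above. Assume that all components of $S_l$ have genus zero and that $\A(\tilde u_l,\cdot)\le A$. Then a subsequence of the images converges to a curve in $\CC_A$. If all $\tilde u_l$ are rooted, the limit lies in $\CC^1_A$.

In particular, $\CC_A$ and $\CC_A^1$ are compact.
\end{lem}

\begin{proof}
By \eqref{eq:slices}, the area of $\tilde u_l$ in any slab $[c,c+1]\times M$ is at most $2A$. Fish's theorem \cite[Theorem A]{Fi} states that curves of bounded area and genus in a compact region, with boundary on the boundary of the region, have a subsequence that Gromov converges after the region is slightly shrunk. Apply it to an exhaustion by slabs and take a diagonal subsequence. The images converge to a closed $J$-holomorphic subvariety. Its normalization $\tilde u=(a,u):S\to\R\times M$ is proper and satisfies $\A(\tilde u,\cdot)\le A$.

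For generic $b<c$, each connected component of $\{b\le a\le c\}\subset S$ is covered, possibly with branching, by a component of the Gromov limit. The latter has genus zero. If the $\tilde u_l$ are rooted, it also has at most one boundary circle at level $c$. Both properties descend under branched coverings. In particular, $S$ has genus zero.

Each non-compact component of $\{|a|\geq T\}$ crosses all distant slabs on one side. By monotonicity, it has area at least a fixed $\hbar>0$ in each of them. Hence $S$ has at most $4A/\hbar$ ends. It has no compact component, by Stokes' theorem. So $S$ has finitely many components, each a planar surface of finite type.

The functions $\min(|a|/T,1)$ equal $1$ near the ends and tend to $0$ on compact sets as $T\to\infty$. By \eqref{eq:slices}, their Dirichlet energy is at most $2A/T$. Therefore every end has infinite modulus and is a puncture. This proves both assertions.
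\end{proof}

\begin{defi}
Two curves are non-crossing if their intersection has no isolated point. Equivalently, each point of the intersection lies on a common component. Two curves $C,C'\subset\R\times M$ are parallel if $C$ and $\tau_cC'$ are non-crossing for every $c\in\R$.
\end{defi}

The first notion makes sense in any almost complex four-manifold.

\begin{lem}\label{lem:closed}
Gromov limits of non-crossing pairs are non-crossing. Hence both relations are preserved by the limits in Lemma \ref{lem:compact}.
\end{lem}

\begin{proof}
Let $C_l\to C$ and $C_l'\to C'$, and suppose that $p$ is isolated in $C\cap C'$. Take a small closed ball $D$ around $p$ with $C\cap C'\cap D=\{p\}$. For large $l$, the curves $C_l$ and $C_l'$ do not meet near $\partial D$. Their intersection number in $D$ is then that of the two Gromov limits, which is positive. So they meet in $D$, and a common component passes through the interior of $D$. A small ball contains no closed holomorphic curve, so this component reaches $\partial D$. This is a contradiction.
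\end{proof}

\subsection{Asymptotics and intersections}\label{sec: asymptotics}

Assume in this subsection that $\alpha$ is nondegenerate. Use the metric $\alpha\otimes\alpha+d\alpha(\cdot,J\cdot)$ on $M$, and parametrize periodic orbits $x:\R/T\Z\to M$ by Reeb time. The asymptotic operator $-J\mathcal L_R$ on $x^*\xi$ has discrete spectrum not containing $0$. Its eigenvectors vanish nowhere, and their winding number is a nondecreasing function of the eigenvalue \cite{HWZ95}.

\begin{thm}[Hofer--Wysocki--Zehnder \cite{HWZ96}, Siefring \cite{Si1,Si2}]\label{thm:Siefring}
\hfill
\begin{itemize}
\item[(i)] For large $|a|$, an end of a nontrivial irreducible curve has the form $(a,t)\mapsto(a,\exp_{x(t)}\eta(a,t))$ with
\[
\eta(a,t)=e^{-\nu|a|}\big(e(t)+o(1)\big).
\]
The remainder tends to zero with its derivatives. The number $\nu>0$ is called the rate, and $e$ is an eigenvector with eigenvalue $-\nu$ at a positive end and $\nu$ at a negative end.
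\item[(ii)] Consider two ends of the same sign over the same simple orbit, lifted to a common period. Their difference is either zero or has an expansion as in (i).
\item[(iii)] Distinct irreducible curves $u,v$ satisfy
\[
u*v=\operatorname{int}(u,v)+\delta_\infty(u,v).
\]
Here $u*v$ is a homotopy invariant, and $\operatorname{int}(u,v)$ is the algebraic number of intersection points. The number $\delta_\infty(u,v)$ is a finite sum over the differences in (ii) between an end of $u$ and an end of $v$, taking all lifts into account. Each term is a fixed positive multiple of the distance between two winding numbers: that of the difference, and that of the eigenvalue of the same sign closest to zero.
\end{itemize}
\end{thm}

Part (iii) is \cite[Theorem 4.4]{Si2}. We only need the following consequence of its last sentence: each term of $\delta_\infty$ is a nondecreasing function of the rate of the corresponding difference.

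\section{Proof of Theorem \ref{thm:main}}

\begin{defi}
A parallel system is a closed, translation invariant set $\LL\subset\CC_A$ whose members cover $\R\times M$, and in which any two members, distinct or not, are parallel.
\end{defi}

We first construct a parallel system, and then show that its components give a finite energy foliation.

\subsection{Stretching the neck}

\begin{thm}[McDuff \cite{McD}, see also \cite{We3}]\label{thm:McDuff}
Let $(X,\omega)$ and $F$ be as in Definition \ref{def:ruled}, and let $\omega'$ be joined to $\omega$ by a path of symplectic forms. For a dense set of $\omega'$-tame almost complex structures, $X$ is a disjoint union of connected holomorphic curves in the class $[F]$. Each is an embedded sphere or a pair of embedded spheres meeting at one point.
\end{thm}

Multiplying $\alpha$ by a positive constant only rescales the coordinate $a$ and the energy. We may therefore assume that $\alpha=e^f\alpha_0$ with $1<f<K-1$ for some $K$. The hypersurface $M$ has a collar with symplectic form $d(e^s\alpha_0)$. It divides $X$ into a part $X_-$ containing $\{s\le0\}$ and a part $X_+$. Define
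\[
(X',\omega')=(X_-,\omega)\cup\big([0,K]\times M,\,d(e^s\alpha_0)\big)\cup(X_+,e^K\omega).
\]
Decreasing $K$ to $0$ deforms this manifold to $(X,\omega)$, so Theorem \ref{thm:McDuff} applies to it. Put $A=\omega'([F])$. The same $K$ and $A$ serve for all contact forms of $\xi$ close to $\alpha$.

\begin{prop}\label{prop:stretch}
Let $J\in\J(\alpha)$, and let $Q\subset\R\times M$ be countable. There are pairwise non-crossing curves $C_p\in\CC_A$, $p\in Q$, with $p\in C_p$.
\end{prop}

\begin{proof}
The substitution $s=a+f$ embeds $([-1,1]\times M,d(e^a\alpha))$ in $X'$. Extend $J$ from this collar to an $\omega'$-compatible structure on $X'$. Identify $(-n,n)\times M$ with $(-1,0)\times M$ by an increasing diffeomorphism of the intervals with slope one near the ends. Replace $J$ on $(-1,0)\times M$ by its push-forward under this identification. The result is again an $\omega'$-compatible structure $J_n$.

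Fix $n$ and approximate $J_n$ by structures as in Theorem \ref{thm:McDuff}. Gromov compactness and a diagonal argument give nodal $J_n$-holomorphic spheres of area $A$ through all points of $Q\cap((-n,n)\times M)$. They are pairwise non-crossing by Lemma \ref{lem:closed}.

Let $\tilde u$ be one of them. On the unchanged part $[0,1]\times M$ of the collar, choose regular values $b<c$ with $e^c-e^b\geq1$. Since $\A(\tilde u,\cdot)$ is nondecreasing,
\[
A\ \ge\ e^c\A(\tilde u,c)-e^b\A(\tilde u,b)\ \ge\ \A(\tilde u,b).
\]
Thus $\A(\tilde u,\cdot)\le A$ on the whole neck $(-n,n)\times M$, which lies below the level $b$. Now let $n\to\infty$, and apply Lemmas \ref{lem:compact} and \ref{lem:closed} along a diagonal subsequence.
\end{proof}

\subsection{Curves at distant heights}

Assume in this subsection and the next that $\alpha$ is nondegenerate. There are finitely many periodic orbits of action at most $A$. Let $d:M\to[0,\infty)$ be the distance to their union. Let $\mathcal N$ be the set of absolute values of the eigenvalues of their asymptotic operators. It is a closed discrete subset of $\R$, with a least element $\nu_0>0$. For $m\in\N$ put
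\[
Z_m=\{|a|\le m\}\ \cup\ \{d=0\}\ \cup\bigcup_{\nu\in\mathcal N,\ \nu\le m}\big\{e^{-m}\le d\,e^{\nu|a|}\le e^m\big\}\ \subset\ \R\times M .
\]
These sets are closed and increase with $m$. By Theorem \ref{thm:Siefring}-(i), every curve in $\CC_A$ is contained in some $Z_m$.

\begin{lem}\label{lem:far}
Let $C,C'\in\CC_A$ be contained in $Z_m$. Suppose that $C$ and $\tau_cC'$ are non-crossing for one value of $c$ with
\[
|c|>c_m:=2m(1+\nu_0^{-1}).
\]
Then every nontrivial component $u$ of $C$ is parallel to every nontrivial component $v$ of $C'$.
\end{lem}

\begin{proof}
We begin with two observations on a nontrivial irreducible curve $w\in\CC_A$ contained in $Z_m$.

First, $w$ meets $\{d=0\}$ only at heights $|a|\le m$. Indeed, near any other point of $\{d=0\}$, the set $Z_m$ is a piece of a trivial cylinder.

Second, the eigenvector $e$ at each end of $w$ satisfies
\begin{equation}\label{eq:size}
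e^{-m}\le|e(t)|\le e^m\qquad\text{for all }t .
\end{equation}
Indeed, let $\nu$ be the rate of the end. For $\nu'\neq\nu$, the function $d\,e^{\nu'|a|}$ tends to $0$ or to $\infty$ along the end. So the end eventually lies in the part of $Z_m$ labelled by $\nu$.

Translation by $c$ multiplies $e$ by $e^{\pm\nu c}$, and $\nu|c|>2m$. Hence, at every end of a nontrivial component of $\tau_cC'$, the function $|e|$ takes its values outside $[e^{-m},e^m]$. In particular, $C$ and $\tau_cC'$ have no common nontrivial component.

A point of $u\cap\tau_cv$ would therefore lie on a common trivial cylinder. By the first observation, its height would satisfy both $|a|\le m$ and $|a-c|\le m$. This is impossible, so $u\cap\tau_cv=\emptyset$.

Now let $b\in\R$ be arbitrary with $\tau_bv\neq u$. The difference of two ends with rates $\nu$ and $\nu'$ has rate at least $\min(\nu,\nu')$. Equality holds unless $\nu=\nu'$ and the leading terms cancel. By \eqref{eq:size} and the remark following it, no cancellation occurs between $u$ and $\tau_cv$. The rates of the individual ends do not change under translation. Comparing term by term, we obtain
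\[
\delta_\infty(u,\tau_bv)\ge\delta_\infty(u,\tau_cv).
\]
Since $u*\tau_bv=u*\tau_cv$, it follows that $\operatorname{int}(u,\tau_bv)\le\operatorname{int}(u,\tau_cv)=0$. By positivity of intersections, $u$ and $\tau_bv$ are disjoint.
\end{proof}

\subsection{The recurrence argument}

\begin{prop}\label{prop:nondeg}
If $\alpha$ is nondegenerate, a parallel system exists for every $J\in\J(\alpha)$.
\end{prop}

\begin{proof}
Choose a sequence $(x_i)_{i\in\N}$ in $\{d>0\}$ that is dense in $M$. Let $\Omega$ be the set of all families $(C_{i,k})\in\CC_A^{\N\times\Z}$ such that, for all indices,
\begin{itemize}
\item[(1)] $(0,x_i)\in C_{i,k}$;
\item[(2)] $\tau_kC_{i,k}$ and $\tau_lC_{j,l}$ are non-crossing.
\end{itemize}
Proposition \ref{prop:stretch}, applied to the points $(k,x_i)$, shows that $\Omega\ne\emptyset$. By Lemmas \ref{lem:compact} and \ref{lem:closed}, $\Omega$ is compact and metrizable. The shift $(C_{i,k})\mapsto(C_{i,k+1})$ is a homeomorphism of $\Omega$. Let $\Omega_0$ be a minimal non-empty closed invariant subset, and fix a family $(C_{i,k})\in\Omega_0$.

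Fix $i$. The conditions that the entry with index $(i,0)$ be contained in $Z_m$, for $m\in\N$, define countably many closed sets that cover $\Omega_0$. By Baire's theorem, one of them has non-empty interior. By minimality, every forward orbit of the shift enters this interior infinitely often. So there is $m_i$ such that
\[
C_{i,k}\subset Z_{m_i}\quad\text{for infinitely many }k>0 .
\]
We may assume that $m_i$ increases with $i$. Choose inductively $k_i>k_{i-1}+c_{m_i}$ with $C_{i,k_i}\subset Z_{m_i}$. Let $u_i$ be a component of $C_{i,k_i}$ through $(0,x_i)$. It is nontrivial because $d(x_i)>0$. By (2) and Lemma \ref{lem:far}, $u_i$ is parallel to $u_j$ whenever $i\ne j$.

Let $\LL$ be the set of all limits of sequences $\tau_{b_l}u_{i_l}$ with $b_l\in\R$ and $i_l\to\infty$. It is closed and translation invariant. It covers $\R\times M$, since every tail of $(x_i)$ is dense. Given two members of $\LL$, equal or not, we can pass to subsequences so that the two approximating sequences have different indices at each step. The two members are then parallel by Lemma \ref{lem:closed}.
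\end{proof}

\subsection{Passing to the degenerate case}

\begin{prop}\label{prop:deg}
A parallel system exists for every $J\in\J(\alpha)$, whether or not $\alpha$ is nondegenerate.
\end{prop}

\begin{proof}
Choose nondegenerate contact forms $\alpha_l$ for $\xi$ converging to $\alpha$ in $C^\infty$ \cite[Proposition 6.1]{HWZ98}. Let $J_l\in\J(\alpha_l)$ agree with $J$ on $\xi$. For large $l$, Proposition \ref{prop:nondeg} gives parallel systems $\LL_l$ with the same constant $A$. They are compact subsets of the compact space of closed subsets of $\R\times M$. A subsequence therefore converges, in the Hausdorff sense, to a compact set $\LL$.

By Lemma \ref{lem:compact}, $\LL\subset\CC_A$. Translation invariance and the covering property pass to the limit. Any two members of $\LL$ are limits of pairs in $\LL_l$, so they are parallel by Lemma \ref{lem:closed}.
\end{proof}

\subsection{Construction of the foliation}

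Theorem \ref{thm:main} follows from Proposition \ref{prop:deg} and the next statement, in which $\alpha$ may be degenerate.

\begin{prop}\label{prop:foliation}
The nontrivial components of the members of a parallel system $\LL$, together with suitable trivial cylinders, form a finite energy foliation with energy bound $A$.
\end{prop}

\begin{proof}
Call these nontrivial components \emph{leaves}. The set of leaves is translation invariant. Let $V\subset M$ be the union of their projections, and put $\B=M\setminus V$.

\smallskip
\emph{Step 1. Distinct leaves are disjoint.}
Let $u\subset C$ and $v\subset C'$ be distinct leaves, with $C,C'\in\LL$, and suppose that they meet at $p$. By positivity of intersections, $u$ meets $\tau_cv$ near $p$ for all small $c$. These points lie on common components of $C$ and $\tau_cC'$. For all but finitely many $c$, such components are trivial cylinders of $C$. Near $p$, both $u$ and $v$ meet these cylinders in finite sets. This leaves only finitely many possible values of $c$, a contradiction.

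\smallskip
\emph{Step 2. Each leaf projects to an injectively immersed surface transverse to $R$.}
By Step 1, a leaf $\tilde u=(a,u)$ is disjoint from its translates $\tau_c\tilde u$, $c\ne0$. So $u(z)=u(z')$ implies $\tilde u(z)=\tilde u(z')$. If $z\ne z'$, this is an intersection of two distinct branches. It would persist after a small translation of one branch. Hence $u$ is injective.

Fix $z$. In a flow box around $u(z)$, write $u=(\psi,t)$, where $t$ is the flow time and $\psi$ takes values in a transverse disk. The product of $\R$ with the orbit segment through $u(z)$ is $J$-holomorphic. Let $n\ge1$ be its intersection index with $\tilde u$ at $z$. Near $z$, the map $\psi$ is an orientation preserving local diffeomorphism away from $z$, and it takes the value $\psi(z)$ only at $z$. Thus it restricts to a connected $n$-fold covering over a small circle around $\psi(z)$.

Suppose that $n\geq2$, and let $\sigma$ generate the deck group. The function $t\circ\sigma-t$ sums to zero over each fiber, so it has a zero. This contradicts the injectivity of $u$. Hence $n=1$, which means that $u$ is immersed and transverse to $R$ at $z$.

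\smallskip
\emph{Step 3. Each component of a limit $C$ of leaves is a leaf or a trivial cylinder in $\R\times\B$.}
Since $\LL$ is compact, $C$ is contained in a member of $\LL$. So its nontrivial components are leaves. By Step 1 and Lemma \ref{lem:closed}, $C$ is parallel to every single leaf $v$. If a trivial cylinder in $C$ met $v$, it would meet every translate of $v$. Every translate would then be a component of $C$, which is impossible.

\smallskip
\emph{Step 4. The set $V$ is open and invariant under the flow.}
Let $u\subset C\in\LL$ be a leaf. Let $W$ be the union of the Reeb trajectories that meet its projection. This set is open by Step 2, and it suffices to show that $W\subset V$.

Take $y\in W$ outside the finitely many orbits that underlie the trivial cylinders of $C$. Choose $C'\in\LL$ through $(0,y)$. Suppose that $(0,y)$ lies on a trivial cylinder $\R\times P\subset C'$. This cylinder meets $\tau_cu$ for every $c$. Choose $c$ so that $\tau_cC$ and $C'$ have no common nontrivial component. Since they are non-crossing, $\R\times P$ must be a component of $\tau_cC$, contrary to the choice of $y$. Hence $y\in V$.

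An arbitrary $y\in W$ is a limit of such points, so $(0,y)$ lies on a limit of leaves. The trajectory of $y$ is not contained in $\B$. By Step 3, $(0,y)$ lies on a leaf.

\smallskip
\emph{Step 5. Conditions (i) and (ii) of Definition \ref{def:fef} hold.}
By Step 4, $\B$ is compact and invariant. Since $\LL$ covers $\R\times M$, each point of $\R\times\B$ lies on a trivial cylinder of energy at most $A$. We add these cylinders to the leaves and obtain a partition of $\R\times M$.

Let $u$ be a leaf and $|c_l|\to\infty$. Any limit of $\tau_{c_l}u$ has zero $d\alpha$-area, so it is a union of trivial cylinders. By Step 3 it lies in $\R\times\B$. Hence the ends of $u$ accumulate only on $\B$. This shows that the projection of $u$ is properly embedded in $V$ and that its asymptotic limits cover orbits in $\B$. It also shows that $\B\ne\emptyset$.

\smallskip
\emph{Step 6. Condition (iii) holds.}
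Let $\tilde u=(a,u)$ be a leaf, $D$ a closed disk in its domain, and $z_0$ an interior point of $D$. Let $p_l\to\tilde u(z_0)$, and let $v_l$ be the leaf through $p_l$. Pass to a subsequence with $v_l\to C$. By Steps 1 and 3, the components of $C$ are disjoint and one of them is $\tilde u$. For small $\epsilon$, the map
\[
(z,c,t)\mapsto\big(a(z)+c,\varphi_t(u(z))\big)
\]
identifies $D\times[-\epsilon,\epsilon]^2$ with a set $N$ that meets $C$ only in $\tilde u(D)$.

For large $l$, the set $v_l\cap N$ avoids $D\times\partial[-\epsilon,\epsilon]^2$. By Step 2, it is transverse to the fibers of $N\to D$. It is therefore a covering of $D$, that is, a union of graphs. The graph through $p_l$ converges uniformly to $\tilde u(D)$. Its Gromov limit covers $\tilde u(D)$ with degree one and has no bubbles. So the convergence is smooth in the interior of $D$.

This applies to a subsequence of any sequence $p_l$. Shrink $D$ slightly. Then, for small $|t|$, the projected leaf through $\varphi_t(u(z_0))$ contains a graph
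\[
\{\varphi_{g_t(z)}(u(z)):z\in D\},\qquad g_t(z_0)=t,
\]
and $g_t\to0$ in $C^\infty$ as $t\to0$. The same argument, applied to each of these graphs, shows that $t\mapsto g_t$ is continuous. Distinct graphs are disjoint, because projected leaves are embedded and are pairwise equal or disjoint. Hence $(z,t)\mapsto\varphi_{g_t(z)}(u(z))$ is continuous and injective. By invariance of domain, it is a foliation chart.
\end{proof}

\section{Proof of Theorem \ref{thm:R4} and Corollary \ref{cor:link}}

\begin{proof}[Proof of Theorem \ref{thm:R4}]
Let $\Lambda$ be the given primitive, and let $W$ be the compact region bounded by $M$. The Liouville vector field of $\Lambda$ is transverse to $M$, and it points outward by Stokes' theorem. Its flow gives a collar on which $\Lambda=e^a\alpha$. Contact forms for $\xi$ close to $\alpha$ correspond to graphs in this collar, which again satisfy the hypothesis. Since $\CC^1_A$ is preserved by the limits in Lemma \ref{lem:compact}, it suffices to prove Proposition \ref{prop:stretch} with the given $A$ and with $\CC^1_A$ in place of $\CC_A$.

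Choose $N\in\N$ with $W\subset B^2(A)\times B^2(NA)$. Compactify this product to $S^2\times S^2$ by adding
\[
\Delta=(\{\infty\}\times S^2)\cup(S^2\times\{\infty\}).
\]
Stretch the part $(-\epsilon,0)\times M$ of the collar as before, keeping $J_n$ standard near $\Delta$. The class $F=[S^2\times\mathrm{pt}]$ has the least positive area. By Gromov's theorem \cite{Gr}, the $J_n$-holomorphic spheres in this class are embedded and foliate $S^2\times S^2$.

Let $\tilde u$ be such a sphere passing through the neck. The integral of $\Lambda$ over a level of the collar is the area of the part of $\tilde u$ inside that level, so it is at most $A$. Taking levels close to $M$ and using that $\A(\tilde u,\cdot)$ is nondecreasing, we get $\A(\tilde u,\cdot)\le A$ on the neck.

The sphere meets $\Delta$ in exactly one point. Suppose that a connected component of its part in a slab had two upper boundary circles. They would cut off two disjoint disks from the sphere. One of the disks, bounded by a circle $\gamma$, would miss $\Delta$. Its area would be $-\int_\gamma\Lambda<0$, which is impossible. So the part of $\tilde u$ in the neck is rooted, and Lemmas \ref{lem:compact} and \ref{lem:closed} finish the proof.
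\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:link}]
Let $P$ be a periodic orbit outside $\B$, and let $\Sigma\in\F$ be a leaf meeting it. The intersection is finite, and all intersection points have the same sign. Truncate $\Sigma$ along loops so close to asymptotic limits $P_z$ that they are homotopic to them in $M\setminus P$. Then
\[
0\ne P\cdot\Sigma=\sum_{z\ \text{positive}}\operatorname{link}(P,P_z)-\sum_{z\ \text{negative}}\operatorname{link}(P,P_z),
\]
and every $P_z$ covers an orbit in $\B$.
\end{proof}

\section{Proof of Theorem \ref{thm:alt}}

Since $\alpha$ is nondegenerate, $\B$ is a finite link and $M\setminus\B$ is connected. Trivialize $\xi$ along $\B$, and let $\rho_P$ be the rotation number of an orbit $P\subset\B$.

Consider an end that covers $P$ with multiplicity $k$ and whose eigenvector has winding number $w$. By Theorem \ref{thm:Siefring}-(i), it meets the boundary of a thin tubular neighborhood of $P$ in one closed curve, of class $(k,w)$. These curves are embedded, and different ends of leaves of $\F$ give disjoint curves. Hence all ends at $P$ have the same primitive class $(k_P,w_P)$.

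By \cite{HWZ95}, $w_P\le k_P\rho_P$ at a positive end, and $w_P\ge k_P\rho_P$ at a negative end. If equality holds, then $\rho_P$ is rational. By nondegeneracy $P$ is hyperbolic, and we are in case (ii). Assume from now on that equality never holds. Then all ends at a given $P$ have the same sign $\epsilon_P$.

\smallskip
\emph{Step 1. All leaves have the same class in $H_2(M,\B)$, and they have ends at every orbit of $\B$.}
Let $n_P(\Sigma)$ be the number of ends of a leaf $\Sigma$ at $P$. Let $c_1(\Sigma)$ be the relative first Chern number of $\xi$ on $\Sigma$. The leaf has genus zero and is transverse to $R$. The formula of \cite{HWZ95} for the number of zeros of the projection of $du$ to $\xi$ therefore reads
\begin{equation}\label{eq:two}
c_1(\Sigma)+\sum_P(\epsilon_Pw_P+1)\,n_P(\Sigma)=2 .
\end{equation}
The coefficient of $P$ in $\partial[\Sigma]$ is $\epsilon_Pk_Pn_P(\Sigma)$. So the left side of \eqref{eq:two} is a linear function of $[\Sigma]\in H_2(M,\B)$.

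Let $\Sigma_l$ be leaves through points $y_l\to y\in M$. By SFT compactness \cite{BEHWZ}, a subsequence of their lifts converges to a connected holomorphic building passing through $y$. As in Step 3 of Proposition \ref{prop:foliation}, each level is parallel to every member of the foliation. Its trivial cylinders thus lie over $\B$. Each of its other non-constant components meets members of the foliation and must cover one of them. Hence, for large $l$,
\[
[\Sigma_l]=\sum_i m_i[\Sigma'_i]
\]
with leaves $\Sigma_i'$ and positive integers $m_i$. By \eqref{eq:two}, $\sum_im_i=1$.

If $y\notin\B$, the only $\Sigma'_i$ is the leaf through $y$. The class of the leaf is therefore a locally constant function on $M\setminus\B$, and hence constant. If $y\in P\subset\B$, the building contains a cover of $\R\times P$. Since it is connected, its nontrivial component has an end at $P$. Then all leaves do, because they have the same class.

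\smallskip
\emph{Step 2. Every leaf $\Sigma$ is a global surface of section.}
Near $P\subset\B$, pass to the $k_P$-fold cover of a tubular neighborhood and use polar coordinates on the transverse disks. An end of $\Sigma$ is the graph of an angle function that converges to the argument of its eigenvector as the radius tends to zero. Since $k_P\rho_P\ne w_P$, there is $T>0$ such that the linearized flow makes more than two full turns relative to this eigenvector in time $T$. By continuity, every trajectory in $M\setminus\B$ that starts close enough to $P$ crosses $\Sigma$ within time $T$, in both time directions.

Suppose that a half-trajectory outside $\B$ misses $\Sigma$. It then stays away from $\B$. Its limit set is a compact invariant set $K\subset M\setminus\B$, which is disjoint from $\Sigma$ by transversality. Take a recurrent point in $K$, and close up a long segment of its trajectory by a $C^1$-small perturbation. We obtain a loop in $M\setminus(\B\cup\Sigma)$ positively transverse to $\F$. It has positive intersection number with some leaf and intersection number zero with $\Sigma$. This contradicts Step 1. \qed

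\section{Proof of Theorem \ref{thm:3bp}}

We use the regularization in elliptic coordinates, see \cite{LS1}. Put
\[
q=\tfrac12-\mu+\tfrac12\cosh(x_1+ix_2),\qquad x\in\R\times\R/2\pi\Z,
\]
and define the momenta $y$ by $y\cdot dx=p\cdot dq$. The function $\hat H=|q+\mu|\,|q-1+\mu|\,(H-E)$ extends smoothly over the collisions. A compact regularized component $M$ is doubly covered by a compact regular component $\widetilde M$ of $\hat H^{-1}(0)$, with deck transformation $(y,x)\mapsto(-y,-x)$.

The form $\lambda=p\cdot dq$ and the Hamiltonian vector field $Y$ of $\hat H$ descend to $M$. The vector field $Y$ spans the kernel of $d\lambda$. Let $\phi_s$ be its flow.

The contact property is established in \cite{AFKP,LS3} for part of the range we need. We include a verification for the whole range as an auxiliary step. The study of the sign of $\partial U/\partial q_2$ on which it rests goes back to Birkhoff and to Nicholls \cite{Ni}.

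\begin{lem}\label{lem:contact}
There is a contact form $\alpha$ on $M$ with $d\alpha=d\lambda$ and $\alpha(Y)>0$.
\end{lem}

\begin{proof}
Let $g=\mu|q-1+\mu|^{-3}+(1-\mu)|q+\mu|^{-3}$, so that $\partial U/\partial q_2=(g-1)q_2$. The projection of $M$ to the plane is a bounded connected component $\mathcal H$ of $\{U\le E\}$, where we set $U=-\infty$ at the primaries.

On a vertical line, $g$ is a decreasing function of $|q_2|$. So a point with $g=1$ maximizes $U$ on its vertical line. If such a point belonged to $\mathcal H$, then the whole line would. Hence $g\ne1$ on $\mathcal H$. Since $g>1$ near the primaries, $g>1$ on $\mathcal H$.

In the original time $t$ we have $\dot q=p+iq$ and $\ddot q_2=2\dot q_1-(g-1)q_2$. With $h=q_2p_2$, this gives
\begin{equation}\label{eq:virial}
p\cdot\dot q-\dot h=\dot q_1^{\,2}+(g-1)q_2^2 .
\end{equation}
At distance $r$ from a primary, $h=O(\sqrt r)$. Thus $h$ extends continuously to $M$. The right side of \eqref{eq:virial} is non-negative, and it vanishes on a time interval only at an equilibrium. Collisions are isolated in time. Consequently the continuous function
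\[
\int_0^1\lambda(Y)\circ\phi_s\,ds-h\circ\phi_1+h
\]
is positive on $M$. Let $\delta>0$ be its minimum, and choose $N\in\N$ with $N\delta>2\max|h|$. The form
\[
\alpha=\frac1N\int_0^N\phi_s^*\lambda\,ds
\]
satisfies $d\alpha=d\lambda$ and $\alpha(Y)>0$.
\end{proof}

The Reeb vector field of $\alpha$ is a positive multiple of $Y$. By Theorem \ref{thm:main}, it remains to check that $(M,\ker\alpha)$ is of ruled type.

Compact subsets of $T^*(\R\times\R/2\pi\Z)$ embed symplectically in $\R^4$. So $\widetilde M$ is a contact-type hypersurface in $\R^4$. It is therefore fillable and, in particular, tight. Its quotient $M$ is tight as well. Now $M$ is $\R P^3$ or $\R P^3\#\R P^3$, and in the second case the contact structure is a connected sum of tight structures on the summands \cite{Co}. In both cases $M$ belongs to the class (a) following Definition \ref{def:ruled}. This proves Theorem \ref{thm:3bp}. \qed

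\end{document}
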